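\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\D{\partial}
\def\vt{\vartheta}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\be}{\mathbf{e}}

\begin{document}

\title[Instability of shock and boundary layers]
{Transverse instability of large-amplitude Navier--Stokes shock and
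boundary layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the multidimensional Evans condition can fail for the
compressible Navier--Stokes equations with constant transport
coefficients, both for an isentropic $\gamma$-law gas and for a
heat-conducting ideal polytropic gas. If the longitudinal viscosity is
at least $100$ times the shear viscosity, then every planar shock layer
of sufficiently large compression ratio is spectrally and nonlinearly
unstable in dimensions $d\ge2$. The corresponding Euler shocks are
uniformly stable by Majda's theorem, which therefore does not extend
to the viscous equations in general. We obtain also transversely
unstable noncharacteristic inflow and outflow boundary layers with no
tangential shear. The proof identifies the large-compression limit of
the Evans function, on the time scale of sound waves behind the shock,
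and determines its sign from a series solution of a pressureless
problem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Nguyen and Zumbrun \cite{NZ1} proved that a one-dimensional
noncharacteristic boundary layer of any amplitude is nonlinearly stable
if its Evans function does not vanish in the closed right half-plane.
Similar reductions hold in several dimensions, for boundary layers
\cite{NZ2,GMWZ2} and for shock layers \cite{Z1,GMWZ1}. These theorems
leave open whether the Evans condition is true for large-amplitude
layers of gas dynamics.

There have been good reasons to expect that for shocks it is. Every
Euler shock of an ideal polytropic gas is uniformly stable \cite{Ma}.
Humpherys, Lyng, and Zumbrun \cite{HLyZ} asked whether this theorem of
Majda extends to Navier--Stokes shock layers, and found numerically
that it does for monatomic and diatomic gases with standard transport
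coefficients. Barker, Monteiro, and Zumbrun \cite{BMZ} observed that
viscous and inviscid stability agreed in the gas-dynamical and
magnetohydrodynamic examples computed up to then. They posed as an open
problem whether viscosity can destabilize an inviscidly stable shock in
such models.

In this paper we prove that it can, for the standard equations of state
and constant coefficients. The instability occurs when the bulk
viscosity and the compression ratio are both large.

\subsection{Equations and assumptions}
In dimension $d\ge2$, with coordinates $(x,y)\in\RR\times\RR^{d-1}$,
consider
\begin{equation}\label{NS}
\begin{aligned}
\rho_t+\Div(\rho u)&=0,\\
\rho(u_t+u\cdot\nabla u)+\nabla p&=\mu\Delta u+(\mu+\eta)\nabla\Div u,
\end{aligned}
\end{equation}
closed in one of two ways.
\medskip

(I) \emph{Isentropic gas:} $p=a_0\rho^\gamma$, with $a_0>0$ and
$\gamma\ge1$.
\medskip

(F) \emph{Full ideal gas:} $p=(\gamma-1)\rho e$, with $\gamma>1$, and
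\begin{equation}\label{energy}
\rho(e_t+u\cdot\nabla e)+p\Div u
=\chi\Delta e+\tfrac\mu2|\nabla u+\nabla u^{tr}|^2+\eta(\Div u)^2 .
\end{equation}
The coefficients $\mu>0$, $\eta$, and $\chi>0$ are constant; $\chi$ is
the heat conductivity divided by the specific heat $c_v$. Our
assumption on the longitudinal viscosity $\nu:=2\mu+\eta$ is
\begin{equation}\tag{V}
\nu\ge100\mu .
\end{equation}

A \emph{shock layer} is a nonconstant steady solution $\bar W(x)$ that
has limits $W_\pm$ as $x\to\pm\infty$. Here $W=(\rho,u)$ or
$(\rho,u,e)$. By Galilean invariance and reflection we take
$\bar u=(U(x),0)$ with $U>0$. Every Lax shock has such a layer, unique
up to translation. It converges exponentially to its endstates, $U$ is
decreasing, and $\bar e$ is increasing. This is elementary in case (I)
and is Gilbarg's theorem \cite{Gi} in case (F).

We use $\rho_-$, $U_-$, and $\nu/(\rho_-U_-)$ as units of density,
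velocity, and length. Then
\[
\nu=1,\qquad \bar\rho\,U\equiv1,\qquad U_-=1,\qquad
U_+=\eps:=\rho_-/\rho_+ ,
\]
and $\mu,\chi$ stand for the ratios $\mu/\nu$, $\chi/\nu$. Our small
parameter is the inverse compression ratio $\eps$. \emph{Throughout,
$\mu$ and $\gamma$ are fixed in case \textup{(I)}, while $\mu$ and
$\chi$ are fixed in case \textup{(F)}.} In case (F),
\[
\eps=\frac{\gamma-1}{\gamma+1}+\frac{2}{(\gamma+1)M_-^2},
\]
so small $\eps$ means that $\gamma$ is near $1$ and the upstream Mach
number $M_-$ is large. No relation between these two is imposed. We put
\[
n:=\gamma\ \text{ in case (I)},\qquad n:=1\ \text{ in case (F)}.
\]

As in \cite{NZ1,CHNZ}, truncation of a shock layer gives
noncharacteristic boundary layers. The \emph{inflow layer} is the
restriction of $\bar W$ to $x>-X$, with all of $W$ prescribed at
$x=-X$. The \emph{outflow layer} is its restriction to $x<X$, with $u$
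(and $e$, in case (F)) prescribed at $x=X$. They describe blowing and
suction through a no-slip wall.

\subsection{Main results}

\begin{definition}
A \emph{growing mode} with wave number $k>0$ and rate $\lambda>0$ is a
nontrivial solution of the linearized equations of the form
\begin{equation}\label{mode}
\begin{aligned}
(\delta\rho,\delta u_1,\delta e)
 &=e^{\lambda t}\cos(ky_1)\,(\bar\rho r,\;w,\;e_+\vt)(x),\\
\delta u_2&=k^{-1}e^{\lambda t}\sin(ky_1)\,g(x),\qquad
\delta u_i=0\quad(i>2),
\end{aligned}
\end{equation}
with $r,w,g,\vt$ smooth and exponentially decaying. For a boundary
layer we require also the homogeneous boundary conditions.
\end{definition}

A growing mode gives a zero of the Evans function in $\re\lambda>0$.

\begin{theorem}[Spectral instability]\label{thm-spec}
Assume \textup{(V)}, and either \textup{(I)} or \textup{(F)}. There
exist a compact interval $\cK\subset(0,\infty)$ of positive length, a
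continuous function $\Lambda_0>0$ on $\cK$, and $\eps_0>0$ with the
following property. Every shock layer with $\eps<\eps_0$ has, for every
$k\in\cK$, a growing mode with rate
\[
\lambda=\sqrt\eps\,\big(\Lambda_0(k)+o(1)\big),
\]
where $o(1)\to0$ uniformly as $\eps\to0$. The number $\Lambda_0(k)$ is
the positive root of
\begin{equation}\label{D0}
D_0(k,\Lambda):=A(k)\sqrt{k^2+\Lambda^2/n}+B(k)-\Lambda^2,
\end{equation}
where $A$ and $B$, defined in Proposition \ref{prop-sign}, depend only
on $k$ and $\mu$.
\end{theorem}

\begin{theorem}[Unstable boundary layers]\label{thm-bl}
For each shock layer in Theorem \ref{thm-spec} and each $k\in\cK$, the
inflow and the outflow layer both have a growing mode with wave number
$k$ for all sufficiently large $X$.
\end{theorem}

For the nonlinear result, let
$\Omega=\RR\times(\RR/2\pi k_0^{-1}\ZZ)^{d-1}$, where some integer
multiple of $k_0$ lies in $\cK$. Every sufficiently large period has
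this property.

\begin{theorem}[Nonlinear instability]\label{thm-nl}
Let $\bar W$ be a shock layer as in Theorem \ref{thm-spec} and let
$s>d/2+2$ be an integer. There exist $W_1\in H^\infty(\Omega)$ and
$\delta_*,C>0$ such that, for all small $\delta>0$, the solution $W$
with initial data $\bar W+\delta W_1$ satisfies
\[
\inf_{h\in\RR}\|W(t)-\bar W(\cdot-h)\|_{H^s(\Omega)}\ge\delta_*
\]
at some time $t\le C|\log\delta|$ in its interval of existence.
\end{theorem}

\subsection{Discussion and open problems}

The instability is invisible to the inviscid theory. All our shocks
satisfy Majda's uniform stability condition \cite{Ma}. In case (I) that
condition is $M_+^2(\eps^{-1}-1)<1$, where $M_+$ is the downstream Mach
number, and its left side equals $(1-\eps)/(\gamma p_+)$ with
$p_+>1-\eps$. The inviscid problem governs the Evans function at low
frequencies \cite{ZS}. Our modes instead have wavelength comparable to
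the width of the layer.

It is also invisible to the one-dimensional theory, which involves
$\nu$ but not $\mu$. Isentropic shock layers are stable in one
dimension at every amplitude, by work of He and Huang \cite{HH}.
Humpherys \cite{Hu} recently proved one-dimensional spectral stability
of sufficiently strong ideal-gas layers for a range of parameters that
includes $1<\gamma<3$, $\chi/\nu=1$. Thus in both models there are
layers that are stable in one dimension and unstable in two.

Earlier rigorous verifications of multidimensional stability concern
small amplitudes; see \cite{FS,WW} for shocks and \cite{GMWZ2} for
boundary layers. Viscous instability of inviscidly stable shocks was
found numerically in \cite{BFZ} for systems other than gas dynamics.
A different, mainly longitudinal, viscous mechanism has been proposed
in the physics literature \cite{Ch}. Serre and Zumbrun \cite{SZ} showed
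that nonisentropic inflow layers can be unstable in one dimension,
whereas the one-dimensional study \cite{CHNZ} found only stable
isentropic layers. We know of no earlier proof that an inviscidly
stable Navier--Stokes shock can be transversely unstable.

The mechanism can be described informally. As $\eps\to0$ the layer
becomes a light pressureless gas, slowed by viscosity, that falls on a
dense gas nearly at rest. A dent in the surface of the dense gas
focuses the incoming stream. The focused stream presses the dent
deeper, which gives the term containing $A$ in \eqref{D0}. It also
deposits tangential momentum that drives dense gas into the dent, which
gives the term $B$. When the shear viscosity is small, the vorticity
generated inside the layer tips the balance in favor of the first
effect. The second effect is familiar from Vishniac's theory of thin
shells \cite{Vi}.

The pressureless limit was used in one dimension in \cite{HLZ,CHNZ},
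and our flux variables are a variant of those in \cite{HLyZ}. The new
steps are the scaling $\lambda\sim\sqrt\eps$, in which the motion of
the dense gas survives in the limit, and the sign computation of
Section \ref{sec-outer}. The passage to boundary layers is the
standing-shock limit of Zumbrun \cite{Z2}. The nonlinear argument
follows the bootstrap method of Guo and Strauss \cite{GS}.

Condition (V) is thermodynamically admissible, and viscosity ratios in
the hundreds or thousands are reported for gases such as carbon dioxide
\cite{Cr}. However, we do not estimate $\eps_0$, and we make no claim
about experiments. The range (V) is disjoint from the range
$|\eta|\le\mu$ adopted in \cite[Example 1.1]{NZ1} and \cite{HLyZ}, so
there is no conflict with the computations of \cite{HLyZ}. Stability in
that range, the best constant in (V), and the nonplanar flows that
replace the unstable layer are left open.

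\section{The eigenvalue problem}

In case (I) we set $T\equiv1$ and $b=\beta=0$, and delete the unknowns
$\vt,H$ below together with their equations. In case (F) we set
\[
T:=\bar e/e_+,\qquad \beta:=1/e_+,\qquad b:=\bar p/T .
\]
Until Section \ref{sec-bl}, constants $c,C>0$ are independent of the
layer, and $\eps$ is small.

\subsection{Profile estimates}
Conservation of momentum gives, in both cases,
\begin{equation}\label{prof}
U'=U-1+\bar p-p_-=U-\eps+\bar p-p_+,\qquad
\bar p=p_+(\eps/U)^nT .
\end{equation}
In case (F), conservation of energy gives
$\chi\bar e'=\bar e-e_--J(U)$, where $J(U):=\frac12(1-U)^2+p_-(1-U)$.
Hence $e_+=e_-+J(\eps)$ and
\begin{equation}\label{profT}
\chi T'=T-1+\beta\big(J(\eps)-J(U)\big).
\end{equation}
Fix the translation by $U(0)=2\eps$, and put
\[
\ell:=|\log\eps|,\qquad x_\eps:=\eps\ell^2,\qquad U_0(x):=1-e^x .
\]

\begin{lemma}\label{lem-prof}
\textup{(i)} We have $1-\eps<p_+\le1$, $\beta\le3$,
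$0\le\bar p,b\le\eps/U$, and $0\le1-T,\,T'\le C(U-\eps)$.

\textup{(ii)} We have $|U-U_0|\le C\eps\ell$ for $x\le0$,
$U\ge c(\eps+|x|)$ on $[-1,0]$, and
$\int_{-1}^{x_\eps}U^{-1}dx\le C\ell^2$.

\textup{(iii)} We have $0<U-\eps\le\eps e^{-x/(3\eps)}$ for $x\ge0$.
\end{lemma}

\begin{proof}
Since $p_+=1-\eps+p_-$ and $0<p_-\le\eps p_+$, the bounds on $p_+$,
$\bar p$, $b$ follow. Also $e_+\ge(1-\eps)^2/2$. The bounds on $T$
follow from \eqref{profT}, because $T'\ge0$ and $T\le1$.

For $x\le0$ we have $\bar p\le1/2$, so $U'\le U-1/2$. Therefore
$U\ge\min\{1/4,\,2\eps+|x|/4\}$. Together with $U\ge\eps$, this gives
the last two claims of (ii). Since
$(U-U_0)'=(U-U_0)+O(\eps/U)$,
\[
|U-U_0|(x)\le2\eps+C\eps\int_x^0e^{x-x'}U(x')^{-1}dx'\le C\eps\ell .
\]
For $x\ge0$ we have $U\le2\eps$, and \eqref{prof} gives
$U'\le(U-\eps)(1-p_+/U)\le-(U-\eps)/(3\eps)$.
\end{proof}

\subsection{First-order formulation}
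For a perturbation \eqref{mode}, define
\[
f:=r+w/U,\qquad q:=n\bar pr+b\vt,\qquad
\Pi:=q-w'-g,\qquad \omega:=g'+k^2w .
\]
These are the amplitudes of the perturbations of $\rho u_1$, $p$,
$p-\Div u$, and $\D_{y_1}(\D_xu_2-\D_{y_1}u_1)$. Linearizing
\eqref{NS}--\eqref{energy} gives
\begin{equation}\label{lin}
\begin{aligned}
\lambda r+Uf'+g&=0,\\
\lambda w/U+w'+U'f+\Pi'&=-\mu\omega,\\
\lambda g/U+g'-k^2\Pi&=\mu\omega',\\
\lambda\vt/U+\vt'+T'f-\chi(\vt''-k^2\vt)
&=\beta\big[2U'(w'+\eta g)-U'q-\bar p(w'+g)\big].
\end{aligned}
\end{equation}
Let $\Sigma:=\bar p-U'=1+p_--U$, and introduce the fluxes
\[
F:=\Pi+w+Uf,\qquad G:=g-\mu\omega,\qquad
H:=\chi\vt'-\vt-\beta\Sigma w .
\]
Since $\eta=1-2\mu$ and $\Sigma'=-U'$, system \eqref{lin} is equivalent
to the following system for $Y=(f,w,F,G,g,\vt,H)$, in which
$\Pi=F-w-Uf$:
\begin{equation}\label{ode}
\begin{aligned}
Uf'&=-\lambda(f-w/U)-g,\\
w'&=n\bar p\,(f-w/U)+b\vt-\Pi-g,\\
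F'&=G-2g-\lambda f,\\
G'&=k^2\Pi-\lambda g/U,\\
\mu g'&=g-G-\mu k^2w,\\
\chi\vt'&=\vt+H+\beta\Sigma w,\\
H'&=(\chi k^2+\lambda/U)\vt+T'f
   +\beta\big[U'(\Pi+w)+(\Sigma+4\mu U')g\big].
\end{aligned}
\end{equation}
The system has dimension $2N+1$, where $N=2$ in case (I) and $N=3$ in
case (F). Its coefficients are real for real $\lambda$.

\section{The pressureless problem}\label{sec-outer}

On setting $\lambda=\bar p=b=0$ and $U=U_0$, the first five equations
of \eqref{ode} become a closed system on $x<0$:
\begin{equation}\label{outer}
\begin{gathered}
U_0f'=-g,\qquad w'=-\Pi-g,\qquad F'=G-2g,\\
G'=k^2\Pi,\qquad \mu g'=g-G-\mu k^2w,\qquad \Pi=F-w-U_0f .
\end{gathered}
\end{equation}
As $U_0$ is decreasing, $|U_0f|(x)\le|f(-1)|+\max_{[-1,x]}|g|$ on
$[-1,0)$. By Gronwall's inequality, $w,F,G,g$ are Lipschitz up to
$x=0$. Their values there depend continuously on $k$ and on the data at
$x=-1$.

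\subsection{Series solutions}
Define
\[
P(m):=m^2-m-k^2,\qquad Q(m):=m-\mu(m^2-k^2).
\]
Let $\sigma$ be the positive root of $P$, and let $\tau>0>-\tau'$ be
the roots of $Q$. Then $\max\{1,k\}<\sigma<\tau$, and
\begin{equation}\label{Qid}
\begin{gathered}
Q(m)=(1-\mu)m-\mu P(m)=\mu(\tau-m)(m+\tau'),\\
\tau-\tau'=1/\mu,\qquad \tau\tau'=k^2 .
\end{gathered}
\end{equation}
For functions decaying exponentially at $-\infty$, put
$I:=\int_{-\infty}^xg$. Then \eqref{outer} is equivalent to
\begin{equation}\label{red}
U_0f'=-g,\qquad P(\D_x)G=k^2e^xf,\qquad Q(\D_x)I=(1-\mu)G,
\end{equation}
together with
\begin{equation}\label{wF}
w=-G/k^2-I,\qquad F=\int_{-\infty}^xG-2I .
\end{equation}
Indeed, \eqref{wF} is the integrated form of the equations for $w$ and
$F$. The second equation of \eqref{red} is the derivative of
$G'=k^2(F-w-U_0f)$, and the third is the equation for $g$. The same
computation with $U_0\equiv1$ shows that the limiting matrix of
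\eqref{outer} at $-\infty$ has as eigenvalues the four roots of $PQ$.
Its fifth eigenvalue is $0$, with eigenvector $f=F=1$, $w=G=g=0$. The
exponentially decaying solutions therefore form a space of dimension
two.

Let $m_0\in\{\sigma,\tau\}$ and $\NN=\{1,2,\dots\}$. For
$m\in m_0+\NN$, define
\begin{equation}\label{rec}
h_m:=\frac{k^2}{(m-1)P(m)},\qquad
s_m:=\frac{(1-\mu)m}{Q(m)}\,h_m,\qquad
c_m:=(1-s_m)c_{m-1},
\end{equation}
with $c_{m_0}=1$. If $m_0=\sigma$ we require $\tau-\sigma\notin\NN$.
Comparing coefficients in \eqref{red}, we obtain a solution $Y^{m_0}$
with
\begin{equation}\label{series}
\begin{gathered}
f=-\sum_{m\ge m_0}\frac{c_m}{m}e^{mx},\qquad
g=e^{m_0x}-\sum_{m>m_0}s_mc_{m-1}e^{mx},\\
G=G_{m_0}e^{m_0x}-\sum_{m>m_0}h_mc_{m-1}e^{mx},
\end{gathered}
\end{equation}
where $G_\sigma=1$ and $G_\tau=0$. Since $h_m=O(m^{-3})$ and
$s_m=O(m^{-4})$, the series for $g$ and $G$ converge absolutely on
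$x\le0$, and $g(0)=\lim c_m$.

We write $\tilde c_m$ for the coefficients of $Y^\tau$ and reserve
$c_m$ for those of $Y^\sigma$. As $s_m<0$ for $m>\tau$, the sequence
$\tilde c_m$ increases, and $g^\tau(0)=\tilde c_\infty\ge1$.
Consequently, for each $k>0$ there is a nontrivial decaying solution
$Y^*$ of \eqref{outer} with
\[
g^*(0)=0 .
\]
It is unique up to a factor and can be chosen continuous in $k$.

\subsection{The sign condition}

\begin{proposition}\label{prop-sign}
Let $0<\mu\le1/100$. For at least one of the values $k^2=12$ and
$k^2=20$, we have $w^*(0)\ne0$, and the numbers
\[
A(k):=F^*(0)/w^*(0),\qquad B(k):=G^*(0)/w^*(0)
\]
satisfy $kA(k)+B(k)>0$.
\end{proposition}

\begin{proof}
\emph{Step 1: choice of $k$.} The two values of $k^2$ give $\sigma=4$
and $\sigma=5$. In both cases $\tau>1/\mu\ge100$ and $\tau'<\mu k^2$.
The corresponding roots $\tau_{12}$, $\tau_{20}$ satisfy
\[
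(\tau_{20}-\tau_{12})(1/\mu+\tau'_{12}+\tau'_{20})=8,
\]
so $7\mu\le\tau_{20}-\tau_{12}\le8\mu$. Hence one of them has distance
at least $3\mu$ from $\ZZ$. We take that value of $k$.
\smallskip

\emph{Step 2: the coefficients.} The numbers $h_m$ are positive and
decreasing, $h_{\sigma+1}=(\sigma-1)/(2\sigma)\le2/5$, and
$h_m\le22m^{-3}$ for $m\ge50$. Thus, along any sequence with unit
spacing,
\begin{equation}\label{tail}
\sum_{m>\tau}h_m\le22(\mu^3+\mu^2/2)\le12\mu^2 .
\end{equation}
Now let $m>\sigma$ be an integer. By \eqref{Qid},
$|s_m|\le h_m/(\mu|\tau-m|)$, and $s_m\ge h_m$ if $m<\tau$. It follows
that $s_m\le2h_m\le4/5$ for $m\le\tau/2$, that
$s_m\le176\mu^3/(3\mu^2)<3/5$ for $\tau/2<m<\tau$, and that
\[
\sum_{m>\tau}|s_m|\le22\mu/3+12\mu\le1/5 .
\]
So all $c_m$ are positive. They decrease up to the index
$m_1=\lfloor\tau\rfloor$, and then increase to a limit
$c_\infty\le e^{1/5}c_{m_1}\le\frac54c_{m_1}$.

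Take $Y^*=Y^\sigma-(c_\infty/\tilde c_\infty)Y^\tau$. Then
\begin{equation}\label{Gstar}
G^*=e^{\sigma x}-\sum_{m\in\sigma+\NN}\xi_me^{mx}
+\sum_{m\in\tau+\NN}\tilde\xi_me^{mx},
\end{equation}
where $\xi_m=h_mc_{m-1}>0$ and $0<\tilde\xi_m\le c_\infty h_m$. For
$m\le m_1$ we have $\xi_m\le s_mc_{m-1}=c_{m-1}-c_m$. With
\eqref{tail}, this gives
\begin{equation}\label{sums}
\sum\xi_m\le1-c_{m_1}+15\mu^2c_{m_1}<1,\qquad
\sum\tilde\xi_m\le15\mu^2 .
\end{equation}

\emph{Step 3: the boundary values.} The last equation of \eqref{red}
can be written
$\big(\mu e^{\tau'x}(\tau I-I')\big)'=(1-\mu)e^{\tau'x}G$. Since
$I'(0)=g^*(0)=0$,
\[
I(0)=\alpha\int_{-\infty}^0e^{\tau'x}G^*dx,\qquad
\alpha:=\frac{1-\mu}{\mu\tau}\in(0,1).
\]
By \eqref{wF}, the numbers $-w^*(0)$ and $kF^*(0)+G^*(0)$ are therefore
obtained from \eqref{Gstar} by replacing each $e^{mx}$ with
\[
\frac1{k^2}+\frac{\alpha}{m+\tau'}\qquad\text{and}\qquad
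E(m):=1+\frac km-\frac{2k\alpha}{m+\tau'},
\]
respectively. The first expression is positive and decreasing in $m$,
so \eqref{sums} gives $w^*(0)<0$. It remains to prove that
$kF^*(0)+G^*(0)<0$.
\smallskip

\emph{Step 4: the sign.} Write
\[
E(m)=1-\frac km+\varrho(m),\qquad
\varrho(m)=2k\,\frac{(1-\alpha)m+\tau'}{m(m+\tau')}>0 .
\]
Then $E(m)>0$ for $m\ge\sigma$, and $m^2\varrho(m)$ is increasing.
From $Q(\sigma)=(1-\mu)\sigma$ and \eqref{Qid} we get
$\alpha/(\sigma+\tau')=1/\sigma-1/\tau$, so
$\varrho(\sigma)=2k/\tau\le k/50$. For $m>\tau$ we have
$E(m)\le1+k/m\le1.05$, so the last sum in \eqref{Gstar} contributes
less than $0.002$. Keeping only six terms of the first sum, we find
\begin{equation}\label{keyineq}
kF^*(0)+G^*(0)\le1-\frac k\sigma-S_1+\frac{k}{50}(1-S_2)+0.002,
\end{equation}
where
\[
S_1:=\sum_{m=\sigma+1}^{\sigma+6}\xi_m\Big(1-\frac km\Big),\qquad
S_2:=\sum_{m=\sigma+1}^{\sigma+6}\xi_m\frac{\sigma^2}{m^2}<1 .
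\]
For these $m$, \eqref{Qid} and $\mu/(1-\mu)\le1/99$ give
$s_m\le h_m/(1-P(m)/(99m))$. The recursion \eqref{rec} then yields the
following bounds.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|cccccc}
 &m-\sigma&1&2&3&4&5&6\\ \hline
 &h_m=&3/8&2/15&1/15&3/77&1/40&2/117\\
k^2=12&s_m\le&.382&.138&.070&.042&.027&\\
 &\xi_m\ge&.375&.082&.035&.019&.011&.007\\ \hline
 &h_m=&2/5&5/33&5/63&5/104&2/63&1/45\\
k^2=20&s_m\le&.407&.157&.084&.052&.035&\\
 &\xi_m\ge&.400&.089&.039&.022&.013&.009
\end{array}
\]
For $k^2=12$ we get $S_1\ge0.189$ and $S_2\ge0.29$, so the right side
of \eqref{keyineq} is at most
\[
0.134-0.189+0.070\cdot0.71+0.002<0 .
\]
For $k^2=20$ we get $S_1\ge0.174$ and $S_2\ge0.35$, so it is at most
\[
0.106-0.174+0.090\cdot0.65+0.002<0 .\qedhere
\]
\end{proof}

By continuity, $w^*(0)\ne0$ and $kA+B>0$ on a compact interval $\cK$
around the value of $k$ just found. \emph{We fix this $\cK$ and
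normalize $w^*(0)=1$ from now on.} In terms of
\[
\kappa:=\sqrt{k^2+\Lambda^2/n},
\]
we have $D_0=A\kappa+B-n(\kappa^2-k^2)$. This is a concave quadratic in
$\kappa$ that is positive at $\kappa=k$. Hence $D_0(k,\cdot)$ has
exactly one positive root $\Lambda_0(k)$, which is simple and
continuous in $k$.

\begin{remark}
Some restriction on $\mu$ is needed here. For $\mu=1$, system
\eqref{outer} has the solution $f=g=0$, $w=e^{\sigma x}$,
$F=(1-\sigma)w$, $G=-k^2w$, for which $A$ and $B$ are both negative.
\end{remark}

\section{The large-compression limit}\label{sec-limit}

In this section we consider a sequence of shock layers with
$\eps\to0$ along which $\beta$ converges. We set
\[
\lambda=\sqrt\eps\,\Lambda,
\]
with $(k,\Lambda)$ in a compact subset of $(0,\infty)^2$. All estimates
and limits are uniform in $(k,\Lambda)$. Near and behind $x=0$ we use
the rescaled unknown
\[
\hat Y:=(j,w,F,G,g,\vt,H),\qquad j:=\lambda f .
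\]

\subsection{The upstream region}\label{sec-up}
By Lemma \ref{lem-prof}, $U\to\max\{U_0,0\}$ uniformly on $\RR$. By
\eqref{profT},
\[
1-T(x)=\beta\int_0^\infty e^{-x'}\big(J(\eps)-J(U(x+\chi x'))\big)dx',
\]
so $T$ and $T'$ also converge uniformly. Thus the coefficients of
\eqref{ode} converge uniformly on $(-\infty,-\delta]$ for each
$\delta>0$. The limit system does not involve $\Lambda$. It is block
triangular: it consists of \eqref{outer} and, in case (F), of two
equations for $(\vt,H)$ with homogeneous part
$\chi(\vt''-k^2\vt)=\vt'$.

At $-\infty$ the limit system has $N$ eigenvalues larger than $k$ and
$N+1$ nonpositive eigenvalues. After conjugation by $e^{kx/2}$ it has
an exponential dichotomy on $(-\infty,-1]$. Such dichotomies persist
under uniformly small changes of the coefficients, and their unstable
subspaces vary continuously \cite[Lecture 4]{Co}. Therefore the
solutions of \eqref{ode} that are $O(e^{kx/2})$ at $-\infty$ form a
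space $\cU^\eps$ of dimension $N$. Its trace at $x=-1$ is continuous in
$(k,\Lambda)$ and converges to the trace of the corresponding space
$\cU^0$ of the limit system.

By triangularity, $\cU^0$ has a basis $Y^0_1,\dots,Y^0_N$ of the
following form. The first five components of $Y^0_1$ and $Y^0_2$ are
$Y^*$ and $Y^\tau$. In case (F), the first five components of $Y^0_3$
vanish, and its component $\vt$ is an exponential with $\vt(0)=1$.

\subsection{The inner layer}
The coefficients of \eqref{ode} become singular near $x=0$. The next
lemma shows that, across this region, the normal velocity $w$ is
converted into the rescaled mass flux $j$.

\begin{lemma}\label{lem-inner}
Let $Y^\eps$ solve \eqref{ode}, let $Y^0$ solve the limit system, and
suppose that $Y^\eps(-1)\to Y^0(-1)$. Then
\[
\hat Y^\eps(x_\eps)\to
\big(\Lambda^2w^0,\;0,\;F^0,\;G^0,\;g^0,\;\vt^0,\;H^0\big)\big|_{x=0^-}.
\]
\end{lemma}

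\begin{proof}
\emph{Uniform bounds.} We drop the superscript $\eps$ and work on
$[-1,x_\eps]$. Put
\[
Z:=(F,G,g,\vt,H),\qquad M(x):=|f(-1)|+\max_{[-1,x]}|(w,Z)|,\qquad
a:=n\bar p/U>0 .
\]
Since $\lambda>0$, the first equation of \eqref{ode} gives
\[
|f(x)|\le M(x)\Big(1+\int_{-1}^x(U^{-1}+\lambda U^{-2})\Big).
\]
Since $U$ decreases, Lemma \ref{lem-prof}(ii) then yields
\begin{equation}\label{fbound}
|Uf|\le CM,\qquad |f|\le C\ell^2(1+\lambda/U)M .
\end{equation}
By Lemma \ref{lem-prof}(i), it follows that $|\Pi|+|T'f|\le CM$.
Because $\bar p\le\min\{1,C\lambda/U\}$, it follows also that
$(\lambda+\bar p)|f|\le C\ell^2(\lambda/U)M$. Hence
\begin{equation}\label{basic}
|Z'|+|w'+aw|\le C\Big(1+\frac{\ell^2\lambda}U\Big)M,\qquad
\int_{-1}^{x_\eps}\frac{\ell^2\lambda}{U}\,dx\le C\sqrt\eps\,\ell^4 .
\end{equation}
As $a>0$, Gronwall's inequality gives $M\le C$.
\smallskip

\emph{The components $Z$.} On $[-1,-\delta]$ we have $Y\to Y^0$. By
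\eqref{basic}, the variation of $Z$ on $[-\delta,x_\eps]$ is at most
$C\delta+o(1)$. Thus $Z^0(0^-)$ exists and $Z(x_\eps)\to Z^0(0^-)$.
\smallskip

\emph{The component $w$.} Let $x_1:=-\sqrt\eps$. Since
$\int_{-1}^{x_1}a\le C\eps\int_{-1}^{x_1}U^{-2}\le C\sqrt\eps$, the
same argument gives $w(x_1)\to w^0(0^-)$. Also $U(x_1)/\sqrt\eps\to1$
and, by \eqref{prof}, $U'(x_1)\to-1$. Therefore
\[
\psi:=-w(x_1)/U'(x_1)\to w^0(0^-).
\]
Differentiating \eqref{prof} gives $U''+aU'=U'+bT'=O(1)$. So
$z:=w+\psi U'$ vanishes at $x_1$ and satisfies
$|z'+az|\le C(1+\ell^2\lambda/U)$. Using $a>0$ again, we obtain
\begin{equation}\label{transl}
w=-\psi U'+O(\sqrt\eps\,\ell^4)\qquad\text{on }[x_1,x_\eps].
\end{equation}
By Lemma \ref{lem-prof} and \eqref{prof}, $U'(x_\eps)\to0$. Hence
$w(x_\eps)\to0$.
\smallskip

\emph{The component $j$.} We have
$j'=\lambda^2w/U^2-\lambda(j+g)/U$. By \eqref{fbound},
$|j(x_1)|\le C\sqrt\eps\,\ell^2$, and $|j|\le C\ell^2$ on
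$[x_1,x_\eps]$. Moreover
$\int_{x_1}^{x_\eps}\lambda^2U^{-2}\le C\ell^2$. Inserting
\eqref{transl} and integrating, we conclude that
\[
j(x_\eps)=\lambda^2\psi\Big(\frac1{U(x_\eps)}-\frac1{U(x_1)}\Big)
+O(\sqrt\eps\,\ell^6)\to\Lambda^2w^0(0^-).\qedhere
\]
\end{proof}

\subsection{The downstream region}
Let $\cS^\eps$ be the space of values $\hat Y(x_\eps)$ of solutions of
\eqref{ode} that decay exponentially at $+\infty$. Denote the
coordinate vectors by $\be_j,\be_w,\dots,\be_H$.

\begin{lemma}\label{lem-down}
For small $\eps$, the space $\cS^\eps$ has dimension $N+1$ and is
continuous in $(k,\Lambda)$. It converges to the span $\cS^0$ of
\begin{equation}\label{Sbasis}
\be_G+\be_j,\qquad \be_F+\kappa\be_j,\qquad
\be_w-(\Lambda^2/n)\be_j,\qquad \be_H,
\end{equation}
where the last vector is omitted in case \textup{(I)}.
\end{lemma}

\begin{proof}
Write the system as $\hat Y'=\bA(x)\hat Y$. We first treat the constant
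matrix $\bA_+=\bA(+\infty)$. Put
$L:=\lambda/\eps=\Lambda/\sqrt\eps$. We look for solutions proportional
to $e^{-mx}$, and write $S:=L-m$ and $\Xi:=m^2-k^2$. Equations
\eqref{lin} become
\begin{gather*}
\eps Sr+g-mw=0,\qquad Sw-m\Pi=-\mu\omega,\qquad
Sg-k^2\Pi=-\mu m\omega,\\
(S-\chi\Xi)\vt=-\beta p_+(g-mw),
\end{gather*}
with $\omega=k^2w-mg$ and $\Pi=np_+r+p_+\vt-(g-mw)$. The fluxes are
\[
j=\lambda r+Lw,\quad F=\Pi+2w+\eps r,\quad G=g-\mu\omega,\quad
H=-(\chi m+1)\vt-\beta p_+w .
\]

\emph{Vortical modes.} Take $r=\vt=\Pi=0$, $g=mw$, and $S=\mu\Xi$. This
last equation has two real roots $m\sim\pm\sqrt{L/\mu}$. With $w=1/L$
we get $j=G=1$, and the other components tend to zero. Thus
$\hat Y\to\be_G+\be_j$.

The remaining modes have $\omega=0$ and are of the form
\[
w=-m\phi,\qquad g=G=-k^2\phi,\qquad \Pi=-S\phi,\qquad
r=-\frac{\Xi\phi}{\eps S}.
\]
The equations then reduce to
\[
R\,\Xi\phi=p_+\vt,\qquad (S-\chi\Xi)\vt=-\beta p_+\Xi\phi,\qquad
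R:=1+\frac{np_+}{\eps S}-\frac S\Xi .
\]
So $m$ must satisfy $R=0$ in case (I), and $R(S-\chi\Xi)+\beta p_+^2=0$
in case (F). In each of the following three regimes the rescaled
equation converges to one with simple real roots. By the intermediate
value theorem it has real roots converging to these.
\smallskip

\emph{Acoustic modes.} For $m$ near $\pm\kappa$, we have
$\lambda R\to n-\Lambda^2/\Xi$ and $S-\chi\Xi\to\infty$. This gives two
roots $m\to\pm\kappa$. Take $\phi=-1/S$. Then $\Pi=1$, $Lw-m\to0$,
$r=O(1)$, and $w,g,\vt\to0$. For the positive root,
$\hat Y\to\be_F+\kappa\be_j$.
\smallskip

\emph{The fast mode.} For $m=\hat m/\eps$ with $\hat m$ near $n$, we
have $R\to1-n/\hat m$ and $S-\chi\Xi\to-\infty$. This gives a root with
$\hat m\to n$. Take $\phi=-1/m$. Then $w=1$, $\Pi\to-1$,
$\eps r\to-1$, and $\chi m\vt+\beta p_+\to0$. Hence
$F,G,g,\vt,H\to0$, while
\[
j=L\Big(1+\frac{\Xi}{mS}\Big)=\frac{L(mL-k^2)}{mS}\to-\frac{\Lambda^2}n .
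\]

\emph{Thermal modes, in case \textup{(F)}.} For $m=\hat m\sqrt L$ with
$\hat m$ near $\pm\chi^{-1/2}$, we have $\lambda R\to n$ and
$(S-\chi\Xi)/L\to1-\chi\hat m^2$. This gives two roots. Take
$\vt=-1/(\chi m)$. Then $\phi=O(\lambda|m|^{-3})$, $r=O(|m|^{-1})$, and
$j=O(\lambda)$. Thus $\hat Y\to\be_H$.
\smallskip

We have found $2N+1$ eigenvectors of $\bA_+$. They are independent,
because only a vortical and a thermal exponent can coincide, and
$\vt$ vanishes for the former but not for the latter. All exponents are
real with $|m|\ge k$. The $N+1$ eigenvectors with $m>0$ converge to
\eqref{Sbasis}.

We return to variable coefficients. Let $\mathsf P_s$, $\mathsf P_u$ be
the stable and unstable projections of $\bA_+$. Since
$|\bA_+|\le C/\eps$, Cramer's rule bounds the resolvent of $\bA_+$ by a
power of $1/\eps$ on contours of length $O(1/\eps)$ that stay at
distance $k/2$ from the spectrum. Hence
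\[
|e^{\bA_+x}\mathsf P_s|+|e^{-\bA_+x}\mathsf P_u|
\le\eps^{-C}e^{-kx/2}\qquad(x\ge0).
\]
On the other hand, Lemma \ref{lem-prof}(i), (iii) and \eqref{prof} give
\[
\int_{x_\eps}^\infty|\bA-\bA_+|\,dx\le\eps^{-C}e^{-\ell^2/3},
\]
which is smaller than every power of $\eps$. The decaying solutions are
the solutions of
\begin{multline*}
\hat Y(x)=e^{\bA_+(x-x_\eps)}v
+\int_{x_\eps}^xe^{\bA_+(x-x')}\mathsf P_s(\bA-\bA_+)\hat Y\,dx'\\
-\int_x^\infty e^{\bA_+(x-x')}\mathsf P_u(\bA-\bA_+)\hat Y\,dx'
\end{multline*}
with $v=\mathsf P_sv$. The integral operator has norm $o(1)$ in the
supremum norm, with or without the weight $e^{kx/2}$. The contraction
principle gives $\hat Y(x_\eps)=v+o(|v|)$, with continuous dependence
on $(k,\Lambda)$.
\end{proof}

\section{Instability analysis}

\subsection{Spectral instability of shock layers}

\begin{proof}[Proof of Theorem \ref{thm-spec}]
Consider first a sequence of layers as in Section \ref{sec-limit}, and
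let $k\in\cK$. Project the vectors $Y_i^0(-1)$ orthogonally onto the
trace of $\cU^\eps$ at $x=-1$. This defines a basis
$Y_1^\eps,\dots,Y_N^\eps$ of $\cU^\eps$. Likewise, project the vectors
\eqref{Sbasis} onto $\cS^\eps$ to get a basis
$S_1^\eps,\dots,S_{N+1}^\eps$. The Evans function
\begin{equation}\label{evans}
D_\eps(k,\Lambda):=\det\big(\hat Y_1^\eps(x_\eps),\dots,
\hat Y_N^\eps(x_\eps),S_1^\eps,\dots,S_{N+1}^\eps\big)
\end{equation}
is real and continuous. Each of its zeros gives a growing mode.

To compute its limit, replace the coordinate $j$ by
\[
j_*:=\kappa F+G-j-\Lambda^2w/n .
\]
This change of coordinates has determinant $-1$, and it turns
\eqref{Sbasis} into the coordinate vectors of $G,F,w,H$. By Lemmas
\ref{lem-inner} and \ref{lem-down}, $D_\eps$ converges, up to a fixed
sign, to the $N\times N$ determinant with columns
\[
\big(\kappa F_i^0+G_i^0-\Lambda^2w_i^0,\;g_i^0,\;\vt_i^0\big)^{tr}
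\big|_{x=0^-},\qquad i=1,\dots,N .
\]
For the basis chosen in Section \ref{sec-up}, the first column begins
with $(D_0,0)$. In case (F) the third column is $(0,0,1)^{tr}$. Hence
\begin{equation}\label{conv}
D_\eps(k,\Lambda)\to\pm g^\tau(0)\,D_0(k,\Lambda),\qquad g^\tau(0)\ge1,
\end{equation}
uniformly on compact subsets of $\cK\times(0,\infty)$.

Fix $0<\delta<\min\Lambda_0$. By \eqref{conv}, for all but finitely
many layers of the sequence,
\begin{equation}\label{signchange}
D_\eps(k,\Lambda_0(k)-\delta)\,D_\eps(k,\Lambda_0(k)+\delta)<0
\qquad\text{for all }k\in\cK .
\end{equation}
This property does not depend on the choice of continuous real bases.
Since $0\le\beta\le3$, every sequence of layers with $\eps\to0$ has a
subsequence along which $\beta$ converges. So \eqref{signchange} holds
for all layers with $\eps$ sufficiently small, depending on $\delta$.
The intermediate value theorem gives a zero within $\delta$ of
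$\Lambda_0(k)$. As $\delta$ is arbitrary, the theorem follows. We
choose $\eps_0$ so that \eqref{signchange} holds for one fixed $\delta$
whenever $\eps<\eps_0$.
\end{proof}

\subsection{Boundary layers}\label{sec-bl}
From here on the shock layer is fixed, and constants may depend on it.
The inflow and outflow conditions define the subspaces
\[
\cB_{in}=\{f=w=g=\vt=0\},\qquad \cB_{out}=\{w=g=\vt=0\},
\]
of dimensions $N$ and $N+1$. The following lemma is the stability of
constant layers \cite{GMWZ2}; we include the short proof.

\begin{lemma}\label{lem-const}
Let $k,\lambda>0$. At either endstate, the limiting matrix of
\eqref{ode} has no imaginary eigenvalue. Its stable subspace is
complementary to $\cB_{in}$, and its unstable subspace is complementary
to $\cB_{out}$.
\end{lemma}

\begin{proof}
Take \eqref{lin} with constant coefficients. Multiply the four
equations by the complex conjugates of $n\bar pr$, $w$, $g/k^2$, and
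$\vt/(\beta T)$, add, and integrate the real part over an interval. The
pressure terms cancel, and the diffusion terms have a good sign because
$0<\mu\le1$. Suppose that $w=g=\vt=0$ at each finite endpoint and that
the solution decays at each infinite one, or else that the interval is
a period of the solution. Then
\[
\frac\lambda U\int\Big(n\bar pU|r|^2+|w|^2+\frac{|g|^2}{k^2}
+\frac{|\vt|^2}{\beta T}\Big)dx+\frac{n\bar pU}2\big[\,|r|^2\big]\le0,
\]
where the bracket is the value at the right endpoint minus the value at
the left. The bracket is zero for a periodic solution, and for a
solution decaying on $(0,\infty)$ with data in $\cB_{in}$. It is
nonnegative for a solution decaying on $(-\infty,0)$ with data in
$\cB_{out}$. In all three cases the solution vanishes. So the matrix is
hyperbolic, and its stable and unstable subspaces meet $\cB_{in}$ and
$\cB_{out}$, respectively, only at zero. Their dimensions are then at
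most $N+1$ and $N$, hence equal to these numbers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-bl}]
Let $\Lambda$ range over the compact interval whose endpoints appear in
\eqref{signchange}. By Lemma \ref{lem-const}, system \eqref{ode} has
exponential dichotomies on $x\le x_\eps$ and on $x\ge x_\eps$,
uniformly in $\Lambda$. Their projections tend at infinity to the
spectral projections of the limiting matrices. By dimension, the
unstable space on $x\le x_\eps$ is $\cU^\eps$.

For large $X$, the lemma shows that $\cB_{in}$ is the graph of a
uniformly bounded map from the unstable to the stable space at $x=-X$.
Transport it by \eqref{ode} to $x_\eps$. The result is a graph over the
trace of $\cU^\eps$, with slope $O(e^{-cX})$. In the same way,
$\cB_{out}$ transported from $x=X$ back to $x_\eps$ is a graph over
$\cS^\eps$ with slope $O(e^{-cX})$.

In either case, replace the corresponding basis in \eqref{evans} by its
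orthogonal projection onto the transported subspace. The new
determinant is real and continuous in $\Lambda$, and its zeros give
growing modes of the boundary layer. It converges uniformly to $D_\eps$
as $X\to\infty$. By \eqref{signchange}, it has a zero for all large $X$.
\end{proof}

\subsection{Nonlinear argument}
Write $\rho=\bar\rho(1+r)$, $u=\bar u+v$, $e=e_+(T+\vt)$, and put
$V=(r,v,\vt)$ and $V^{II}=(v,\vt)$. The $H^s$ norms of $V$ and
$W-\bar W$ are equivalent. The equations take the form
$V_t=\cL V+\cN(V)$, with linear part
\begin{align*}
r_t&=-Ur_x-\Div v+(U'/U)v_1,\\
v_t&=-Uv_x-U\nabla(n\bar pr+b\vt)
 +U\big(\mu\Delta v+(1-\mu)\nabla\Div v\big)+O(\varpi)V,\\
\vt_t&=-U\vt_x-\beta U\bar p\Div v+\chi U\Delta\vt
 +O(\varpi)(V,\nabla v).
\end{align*}
Here $\varpi=e^{-c|x|}$, and $O(\varpi)$ denotes smooth coefficients
that decay at this rate. For small $|V|$,
\begin{equation}\label{Nbound}
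|\cN(V)|\le C|V|\big(|V|+|\nabla V|+|\nabla^2V|\big)+C|\nabla V|^2 .
\end{equation}
We regard $\cL$ as an operator on $L^2(\Omega)$ with domain
$\{V\in L^2:V^{II}\in H^1,\ \cL V\in L^2\}$. We use the equivalent norm
\[
\|V\|^2:=\int_\Omega\frac{|r|^2}U+\frac1{n\bar pU^2}
\Big(|v|^2+\frac{|\vt|^2}{\beta T}\Big).
\]

\begin{lemma}\label{lem-semi}
The operator $\cL$ generates a $C^0$ semigroup. It has an eigenvalue
$z_*$ with $a_*:=\re z_*>0$ and an eigenfunction $V_*\in H^\infty$,
such that $\|e^{t\cL}\|\le C(a')e^{a't}$ for every $a'>a_*$.
\end{lemma}

\begin{proof}
Integrate by parts in $\re\langle\cL V,V\rangle$; this is justified
since $r_x\in L^2$ on the domain. The term $Ur_x$ contributes zero. The
first-order couplings cancel up to derivatives of the coefficients.
Apart from the dissipation, every remaining term contains a factor
$\varpi|V^{II}|$. Thus, for each $\delta>0$,
\begin{equation}\label{diss}
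\re\langle\cL V,V\rangle\le\delta\|V\|^2-c\|\nabla V^{II}\|^2
+C_\delta\|\varpi^{1/2}V^{II}\|^2 .
\end{equation}
For large real $z$ we can solve $(z-\cL)V=\Phi$. Indeed, the transport
equation determines $r$ with
$\|r\|\le Cz^{-1}(\|\Phi\|+\|v\|_{H^1})$. After substitution, the
equations for $V^{II}$ are coercive on $H^1$, and the Lax--Milgram
theorem applies. By the Lumer--Phillips theorem, $\cL$ is a generator.

Put $\mathcal MV:=C_\delta\varpi\,(0,V^{II})$. By \eqref{diss}, the
operator $\cL-\mathcal M$ has no spectrum in $\re z>\delta$. On that
half-plane $\mathcal M(z-\cL+\mathcal M)^{-1}$ is compact, by
\eqref{diss} and Rellich's theorem. By the analytic Fredholm theorem,
the spectrum of $\cL$ in $\re z>\delta$ is a discrete set of
eigenvalues of finite multiplicity.

Now let $(z-\cL)V=\Phi$ with $\re z\ge2\delta$. From \eqref{diss}, and
from the parabolic equations paired with $V^{II}$, we get
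\begin{align*}
\|V\|^2+\|\nabla V^{II}\|^2&\le C\big(\|V^{II}\|^2+\|\Phi\|^2\big),\\
|z|\,\|V^{II}\|^2&\le C\big(\|V\|^2+\|\nabla V^{II}\|^2+\|\Phi\|^2\big).
\end{align*}
Hence $\|V\|\le C\|\Phi\|$ for large $|z|$. So $\cL$ has only finitely
many eigenvalues in $\re z\ge2\delta$. For small $\delta$ there is at
least one, by Theorem \ref{thm-spec} and the choice of $\Omega$. Let
$z_*$ be one with largest real part.

For $a'>a_*$ the resolvent is uniformly bounded on $\re z\ge a'$. On a
Hilbert space this implies the stated semigroup bound, by the
Gearhart--Pr\"uss theorem \cite{Pr}. Finally, the eigenspace of $z_*$
is invariant under translations in $y$, so it contains a single Fourier
mode. This mode solves an ODE in $x$ with smooth bounded coefficients,
and therefore belongs to $H^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-nl}]
We use the standard local theory \cite{Ka,Z1}: an $H^s$ perturbation of
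$\bar W$ with $\rho$ and $e$ bounded away from zero generates a unique
solution, continuous in $H^s$, for a time depending only on its $H^s$
norm and these lower bounds.

Integration by parts gives
$\|\nabla V\|_{L^4}^2\le C\|V\|\,\|\nabla^2V\|_{L^\infty}$. By
\eqref{Nbound}, Sobolev embedding, and interpolation, there is
$\theta\in(0,1)$ such that
\begin{equation}\label{tame}
\|\cN(V)\|\le C\|V\|\,\|V\|_{W^{2,\infty}}\le C\|V\|^{1+\theta}
\end{equation}
whenever $\|V\|_{H^s}$ is sufficiently small.

Let $V_h$ be the perturbation that represents $\bar W(\cdot-h)$. Then
$\|V_h\|\ge c\min\{|h|,1\}$. For small $h$ we have
$V_h=hV^\sharp+O(h^2)$ in $H^s$, where $\cL V^\sharp=0$. Normalize
$\|V_*\|=1$, take $V_*$ real if $z_*$ is real, and put
\[
V^{lin}(t):=\delta\re(e^{z_*t}V_*).
\]
Eigenvectors for distinct eigenvalues are independent, so
\begin{equation}\label{dist}
\|V^{lin}(t)-hV^\sharp\|\ge c_0\delta e^{a_*t}
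\qquad\text{for all }h\in\RR,\ t\ge0 .
\end{equation}

Let $V$ be the solution with data $V^{lin}(0)$; this defines $W_1$. Fix
a small $\zeta>0$, independent of $\delta$, and define $t_*$ by
$\delta e^{a_*t_*}=\zeta$. Suppose that, for all $t\le t_*$ in the
interval of existence, there is $h(t)$ with
\begin{equation}\label{contra}
\|V(t)-V_{h(t)}\|_{H^s}\le\zeta^2 .
\end{equation}
By the local theory and translation invariance, the solution then
exists on all of $[0,t_*]$.

Let $[0,t']\subset[0,t_*]$ be the largest interval on which
$\|V(t)\|\le2\delta e^{a_*t}$. On this interval
$\|V_{h(t)}\|\le C\zeta$. Hence $|h(t)|\le C\zeta$, and so
$\|V(t)\|_{H^s}\le C\zeta$. Thus \eqref{tame} applies. Duhamel's formula
and Lemma \ref{lem-semi}, with $a'=(1+\theta/2)a_*$, give
\[
\|V(t)-V^{lin}(t)\|\le C(\delta e^{a_*t})^{1+\theta}
\qquad(0\le t\le t').
\]
For small $\zeta$ this forces $t'=t_*$. At $t=t_*$, \eqref{dist} and
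\eqref{contra} now yield
\[
c_0\zeta\le\|V^{lin}-V\|+\|V-V_h\|+\|V_h-hV^\sharp\|
\le C(\zeta^{1+\theta}+\zeta^2),
\]
which is false for small $\zeta$. So \eqref{contra} fails at some time
$t\le t_*\le C|\log\delta|$. This proves the theorem, with $\delta_*$ a
fixed multiple of $\zeta^2$.
\end{proof}

\end{document}
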